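# Path-dependent Hamilton–Jacobi–Bellman equations: the critical Hölder exponent is 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** The comparison principle holds for all uniformly elliptic path-dependent Hamilton–Jacobi–Bellman equations with volatility α-Hölder in the supremum norm if and only if α ≥ 1/2. Below 1/2, a linear equation in one dimension can have no continuous viscosity solution, and the Stroock–Varadhan uniqueness theorem fails. Above 1/2 we also prove comparison, existence and stability for Isaacs equations. All comparison results concern merely semicontinuous functions. Finally, for operators Lipschitz in the derivatives, we show that the Crandall–Lions and Ekren–Touzi–Zhang notions of viscosity solution coincide.

## 1. Introduction

### 1.1 Setting

Let $\Lambda$ be the set of pairs $\theta=(t,\omega)$, where $t\in[0,T]$ and $\omega\in C([0,T];\mathbb R^d)$ is constant on $[t,T]$. It is complete for the metric $|t-t'|+\|\omega-\omega'\|$, where $\|\cdot\|$ is the supremum norm. Write $x=\omega(T)$ for the current value and $\Lambda^t=\{\theta':t'\ge t\}$. We study

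$$\partial_tu+F(\theta,u,\partial_xu,\partial_{xx}u)=0,\qquad t<T, \tag{1}$$

with Dupire's derivatives. All sub- and supersolutions are assumed to have polynomial growth in $\|\omega\|$.

We use Zhou's Crandall–Lions definition [Z]. The class $C^{1,2}_p(\Lambda^t)$ consists of restrictions of functionals on càdlàg paths which, together with their Dupire derivatives, are continuous and of polynomial growth. An upper semicontinuous (usc) function $u$ is a *subsolution* if

$$\partial_t\varphi(\theta)+F(\theta,u(\theta),\partial_x\varphi(\theta),\partial_{xx}\varphi(\theta))\ge0$$

whenever $t<T$, $\varphi\in C^{1,2}_p(\Lambda^t)$, and $u-\varphi$ attains its maximum over $\Lambda^t$ at $\theta$. A lower semicontinuous (lsc) function $v$ is a *supersolution* if $-v$ is a subsolution for $-F(\theta,-r,-p,-X)$. A *solution* is both. We say that *comparison holds* if $u(T,\cdot)\le v(T,\cdot)$ implies $u\le v$ for all such $u,v$.

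### 1.2 Previous results

- Ekren, Touzi and Zhang [ETZ] developed a different notion of solution, based on nonlinear expectations. For that notion, Ren, Touzi and Zhang [RTZ] proved comparison for degenerate equations under $L^p$-type uniform continuity of the operator and of the solutions. They note that their method does not reach the supremum norm.
- For the Crandall–Lions notion, Cosso and Russo [CR] treated the heat equation. Zhou [Z] proved comparison for Bellman equations with Lipschitz coefficients and Lipschitz sub- and supersolutions; see also [CGRR]. Tang and Zhou [TZ] extended comparison, existence and stability to general fully nonlinear equations and to games.
- For uncontrolled, uniformly elliptic delay equations, Kulik and Scheutzow [KS] proved uniqueness in law when the volatility is α-Hölder with α > 1/2.

To my knowledge, existing comparison theorems for nonlinear equations need Lipschitz-type dependence of the volatility on the path. For Markovian diffusions, continuity and ellipticity already give uniqueness in law [SV]. This leaves the question of how much ellipticity helps on path space.

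### 1.3 Results

Say that $F$ satisfies **(B$_\alpha$)**, $0<\alpha\le1$, if

$$F(\theta,p,X)=\max_{c\in\mathbb A}\Big\{\tfrac12\operatorname{tr}\big(\sigma\sigma^\top(\theta,c)X\big)+b(\theta,c)\cdot p+f(\theta,c)\Big\},$$

where $\mathbb A$ is a compact metric space, $\sigma,b,f$ are bounded and uniformly continuous, $\sigma\sigma^\top\ge\lambda I$ with $\lambda>0$, and

$$|\sigma(t,\omega,c)-\sigma(t,\eta,c)|\le c_\sigma\|\omega-\eta\|^\alpha$$

for some $c_\sigma>0$. We use the Hilbert–Schmidt norm for $\sigma$ and the operator norm for $X$.

**Theorem 1 (the threshold).**

(a) If $F$ satisfies (B$_\alpha$) with $\alpha\ge1/2$, comparison holds. For bounded continuous terminal data, the unique solution of (1) is the value function of the relaxed control problem. In the uncontrolled case, $d\xi=b\,dt+\sigma\,dW$ has uniqueness in law.

(b) Let $d=1$ and $\gamma>1/4$. There is a uniformly continuous $\sigma:\Lambda\to[1,2]$ with

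$$|\sigma(t,\omega)-\sigma(t,\eta)|\le C\sqrt\rho\,\log^\gamma(1/\rho),\qquad \rho=\|\omega-\eta\|\le\tfrac12,$$

such that $d\xi=\sigma(t,\xi)\,dW$, $\xi_0=0$, has two strong solutions with mutually singular laws. Comparison fails for $F=\frac12\sigma^2X$, and for some bounded Lipschitz terminal datum (1) has no solution. This $F$ satisfies (B$_\alpha$) for every $\alpha<1/2$.

For general operators put $\langle\omega\rangle=1+\|\omega\|$ and assume:

**(H)** $F$ is continuous and nondecreasing in $X$, $F(\cdot,0,0,0)$ has polynomial growth, and

$$|F(\theta,r,p,X)-F(\theta,r',p',X')|\le L\big(|r-r'|+\langle\omega\rangle|p-p'|+\langle\omega\rangle^2|X-X'|\big).$$

For $\kappa>0$, call symmetric matrices $(X,Y)$ a *κ-pair* if

$$-3\kappa I\le\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le3\kappa\begin{pmatrix}I&-I\\-I&I\end{pmatrix}.$$

The next two conditions are required for every $R$, all $\|\omega\|,\|\eta\|,|r|\le R$, and all κ-pairs. Here $\rho=\|\omega-\eta\|$, and $m_R$ is nondecreasing with $m_R(0+)=0$.

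**(D)** $F(t,\omega,r,p,X)-F(t,\eta,r,p,Y)\le m_R\big(\rho(1+|p|+\kappa\rho)\big)$.

**(E)** $F(t,\omega,r,p,X)-F(t,\eta,r,p,Y)\le m_R(\rho)\,(1+|p|+\kappa\rho)$. Moreover, for some $\lambda_R>0$ and $C_R$, all symmetric $X$, all $Z\ge0$ and all $s\in[1,2]$,

$$F(\theta,r,p,X+Z)\ge F(\theta,r,p,X)+\lambda_R\operatorname{tr}Z,$$
$$|F(\theta,r,sp,sX)-sF(\theta,r,p,X)|\le C_R(s-1)(1+|p|).$$

For example, let $F=\inf_i\sup_j\{\frac12\operatorname{tr}(\sigma_{ij}\sigma_{ij}^\top(\theta)X)+f_{ij}(\theta,r,p)\}$ be continuous, with each term satisfying (H) uniformly in $i,j$. Every κ-pair satisfies

$$\operatorname{tr}(\sigma_1\sigma_1^\top X)-\operatorname{tr}(\sigma_2\sigma_2^\top Y)\le3\kappa|\sigma_1-\sigma_2|^2. \tag{2}$$

Thus (D) holds if the $\sigma_{ij}$ are uniformly Lipschitz in $\omega$ and the $f_{ij}$ have modulus $m_R(\rho(1+|p|))$. Condition (E) holds if the $\sigma_{ij}$ are uniformly elliptic with modulus $o(\sqrt\rho)$ and the $f_{ij}$ have modulus $m_R(\rho)(1+|p|)$.

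**Theorem 2 (general operators).** Under (H) and either (D) or (E), comparison holds.

**Theorem 3 (existence and stability).** Assume (H) and that comparison holds.

(a) For every continuous $g$ of polynomial growth, (1) has a unique solution $u$ with $u(T,\cdot)=g$.

(b) Let $F_n$ satisfy (H) with common constants, and let $F_n\to F$ and $g_n\to g$ uniformly on compact sets. If $u_n$ are solutions for $(F_n,g_n)$ with a common polynomial bound, then $u_n\to u$ uniformly on compact sets.

To state the last result, let $\xi$ be the canonical process. Let $\mathcal P_\ell(\theta)$ be the weakly compact set of laws under which $\xi=\omega$ on $[0,t]$ and $\xi$ is afterwards an Itô process with drift bounded by $\ell$ and diffusion matrix at most $2\ell I$. For $\delta<T-t$ put

$$\tau_\delta=(t+\delta)\wedge\inf\{s\ge t:|\xi_s-x|\ge\delta\}.$$

To a triple $(a,p,X)$ associate the paraboloid

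$$Q(\theta')=a(t'-t)+p\cdot(x'-x)+\tfrac12X(x'-x)\cdot(x'-x).$$

We abbreviate $u(s,\xi(\cdot\wedge s))$ to $u(s,\xi)$. A usc function $u$ is a *$\mathcal P_\ell$-subsolution* if $a+F(\theta,u(\theta),p,X)\ge0$ whenever, for some $\delta>0$,

$$E^P[(u-Q)(\tau,\xi)]\le u(\theta)\quad\text{for all }P\in\mathcal P_\ell(\theta)\text{ and all stopping times }t\le\tau\le\tau_\delta.$$

Up to normalisation of the bounds, this is the Ekren–Touzi–Zhang notion in the form used in [RTZ].

**Theorem 4 (equivalence).** Assume (H) and that $F$ is $\ell$-Lipschitz in $(p,X)$. Then subsolutions and $\mathcal P_\ell$-subsolutions coincide.

In particular, the comparison theorem of [RTZ] holds with the supremum norm and for semicontinuous functions.

The main new results are Theorem 1, case (E) of Theorem 2 with its consequences, and Theorem 4. Case (D) removes the continuity assumption questioned in [Z, Remark 6.7]. That case and its existence statement overlap with [TZ]; I have not compared the hypotheses in detail and claim no priority there. I do not settle Isaacs equations at exactly α = 1/2.

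**Sources of ideas.** The use of the Borwein–Preiss principle on path space comes from [CR, Z]. Our gauge is a modification of Zhou's, and the projection to finite dimensions in Section 4 also follows [Z]. The convex change of unknown in Section 5 is an analytic counterpart of the Girsanov coupling in [KS]. The counterexample uses a cascade of time intervals, as does Tsirelson's [Ts].

We use the functional Itô formula [CF] and the following result.

**Fact** ([Z, Theorem 4.5]). Consider a control problem whose coefficients and rewards are bounded, continuous and uniformly Lipschitz in the path. Its value function is a solution of the corresponding Bellman equation.

## 2. Tools

Say that $\theta'$ *extends* $\theta$ if $t'\ge t$ and $\omega'(\cdot\wedge t)=\omega$. The set $\mathcal E(\theta)$ of extensions is closed. Relative to a base point $\theta$, write

$$h=t'-t,\qquad \Delta=x'-x,\qquad \rho=\|\omega'-\omega\|.$$

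### 2.1 A gauge that is locally a function of the current value

Fix a smooth $\Gamma:\mathbb R^d\to\mathbb R$ with $\Gamma(y)=|y|$ for $|y|\ge\frac12$ and $\frac14\le\Gamma\le\frac12$ elsewhere. Put

$$N(\omega)=\|\omega\|\,\Gamma(x/\|\omega\|),\qquad N(0)=0.$$

Then $N$ is Lipschitz and $\|\omega\|/4\le N(\omega)\le\|\omega\|$.

Let $k\ge3$ and $M=\|\omega\|$. Define $DN^k(\omega)$ and $D^2N^k(\omega)$ as the derivatives at $x$ of $y\mapsto M^k\Gamma(y/M)^k$, and as zero if $M=0$. They are continuous and bounded by $CM^{k-1}$ and $CM^{k-2}$.

**Lemma 1.** (i) For $\theta'\in\mathcal E(\theta)$,

$$\big|N^k(\omega')-N^k(\omega)-DN^k\cdot\Delta-\tfrac12D^2N^k\Delta\cdot\Delta\big|\le C(M+\rho)^{k-3}\rho^3.$$

(ii) For $(\bar t,\bar\omega)\in\Lambda$, the functional $N^k(\omega-\bar\omega)$ belongs to $C^{1,2}_p(\Lambda^{\bar t})$. Its horizontal derivative is zero, and its vertical derivatives are $DN^k$ and $D^2N^k$ evaluated at $\omega-\bar\omega$.

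*Proof.* (i) Suppose $0<\rho\le M/4$. We claim that $N(\omega')=M\Gamma(x'/M)$. This is clear if $M':=\|\omega'\|$ equals $M$. Otherwise $M<M'\le|x|+\rho$, so $|x'|\ge M'-2\rho\ge M'/2$, and both sides equal $|x'|$. Taylor's formula now gives (i). If $\rho>M/4$, every term is $O(\rho^k)$.

(ii) Use the same formula on càdlàg paths. A flat extension does not change $N$. If $|x|<M$, a small vertical bump does not change $M$. If $|x|=M$, then $N=|x+e|$ after a small bump $e$. This gives the stated derivatives. ∎

A *local test functional at* $\theta$ is one that agrees, near $\theta$ in $\Lambda^t$, with an element of $C^{1,2}_p(\Lambda^t)$. The subsolution inequality also holds for these at local maxima. Indeed, adding $K(h^2+N^k(\omega'-\omega))$ with $K,k$ large makes the maximum global.

Classical subsolutions are subsolutions, also locally. To see this, let $\phi\in C^{1,2}_p(\Lambda^t)$ have a local maximum at $\theta$. Itô's formula along processes with arbitrary constant coefficients gives $\partial_t\phi\le0$, $\partial_x\phi=0$ and $\partial_{xx}\phi\le0$ there.

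### 2.2 Jets along extensions

For $t<T$, let $J^+u(\theta)$ be the set of $(a,p,X)$ such that

$$u(\theta')\le u(\theta)+Q(\theta')+O(h^{3/2}+\rho^3)\qquad\text{as }\theta'\to\theta\text{ in }\mathcal E(\theta).$$

A usc function $u$ is a *jet subsolution* if $a+F(\theta,u(\theta),p,X)\ge0$ for all such jets. Jet supersolutions are defined symmetrically. These notions make sense for functions defined only on some $\mathcal E(\theta_0)$.

Call $\varphi$ *regular* at $\theta$ if the expansion holds with equality for some triple, written $(\partial_t\varphi,D\varphi,D^2\varphi)$. Subtracting a regular functional translates $J^+u$ by this triple. Smooth functions of $(t,x)$ are regular, and so are the functionals of Lemma 1(ii). The usual product and chain rules hold because $h\rho\le h^{3/2}+\rho^3$.

### 2.3 The variational principle

The following is a form of the Borwein–Preiss principle; compare [Z, Lemma 2.13].

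**Lemma 2.** Let $f:\Lambda\to[-\infty,\infty)$ be usc with finite supremum, and let $\delta>0$. There are a point $\hat\theta$ and a functional

$$\Pi(\omega)=\sum_{i\ge0}2^{-i}N^4(\omega-\omega_i),\qquad (t_i,\omega_i)\in\Lambda,\quad t_i\le\hat t,\quad \sup_i\|\omega_i\|<\infty,$$

such that $f(\hat\theta)\ge\sup f-\delta$, the function $f-\Pi$ attains its maximum over $\Lambda^{\hat t}$ at $\hat\theta$, and $|D\Pi|+|D^2\Pi|\le\delta$ at $\hat\theta$.

By Lemma 1, $\Pi$ is regular and belongs to $C^{1,2}_p(\Lambda^{\hat t})$. To use Lemma 2 on a closed subset, set $f=-\infty$ outside it.

*Proof.* Fix a small $\epsilon>0$ and start from $D_0=\Lambda$, $f_0=f$. Choose $\theta_i\in D_i$ with $f_i(\theta_i)\ge\sup_{D_i}f_i-4^{-i}\epsilon$, and put

$$f_{i+1}=f_i-2^{-i}N^4(\cdot-\omega_i),\qquad D_{i+1}=\{\theta\in D_i:t\ge t_i,\ f_{i+1}(\theta)\ge f_i(\theta_i)\}.$$

The set $D_{i+1}$ is closed and contains $\theta_i$. On it, $N^4(\omega-\omega_i)\le2^{-i}\epsilon$. Hence $\theta_i\to\hat\theta\in\bigcap D_i$, with $t_i\uparrow\hat t$. The numbers $f_i(\theta_i)$ increase to some $m\le(f-\Pi)(\hat\theta)$.

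A point $\theta\in\Lambda^{\hat t}$ either lies in every $D_i$ or lies in some $D_i\setminus D_{i+1}$. In both cases $(f-\Pi)(\theta)\le m$. The remaining assertions hold for small $\epsilon$. ∎

### 2.4 Two penalties

Assume (H). For $k\ge4$ and $A$ large, $\chi=e^{A(T-t)}(1+N^k(\omega))$ satisfies

$$\partial_t\chi+L\big(\chi+\langle\omega\rangle|D\chi|+\langle\omega\rangle^2|D^2\chi|\big)\le-\chi\le-1. \tag{3}$$

We always take $k$ larger than the growth orders of the data in question. The second penalty supplies compactness.

**Lemma 3.** Given $t_0<T$ and $B>0$, there are continuous $\psi_n\ge0$ and a constant $C_0>0$ with the following properties.

(a) $\psi_n(t_0,\cdot)\le C_0$.

(b) $\psi_n$ is regular and $\partial_t\psi_n+B(|D\psi_n|+|D^2\psi_n|)\le0$. At points with $t_0<t<T$, it is a local test functional with these derivatives.

(c) If $j_n\to\infty$, $\psi_{j_n}(\theta_n)$ is bounded, and $\omega_n(\cdot\wedge t_0)$ converges, then $(\theta_n)$ is relatively compact.

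*Proof.* For an interval $I=[s_1,s_2]$ of length $l$, put $\omega^I=\omega(\cdot\wedge s_2)-\omega(\cdot\wedge s_1)$ and $t^I=(t\vee s_1)\wedge s_2$. Define

$$\psi_I(\theta)=e^{A(s_2-t^I)/l}\big(l^2+N^4(\omega^I)\big).$$

For $t\notin[s_1,s_2)$ this is constant along nearby extensions. For $t\in[s_1,s_2)$ it is regular with $\partial_t\psi_I=-A\psi_I/l$. Since

$$N^3+N^2\le N^4+2N^2\le(T+1)(l^2+N^4)/l,$$

$\psi_I$ satisfies the inequality in (b) for some $A$ independent of $I$.

Let $\mathcal D_j$ be the partition of $[t_0,T]$ into $2^j$ equal intervals, and set

$$\psi_n=\sum_{j\le n}2^{j/2}\sum_{I\in\mathcal D_j}\psi_I.$$

Then $\psi_n(t_0,\cdot)\le e^AT^2\sum_j2^{-j/2}$, which is (a). A bound on $\psi_n(\theta)$ gives $\|\omega^I\|\le C2^{-j/8}$ for $I\in\mathcal D_j$ and $j\le n$. So (c) follows from Arzelà–Ascoli.

For the last assertion of (b), extend $\omega(\cdot\wedge s)$, $0<s\le t$, to càdlàg paths by freezing the path at its left limit $\omega(s-)$. For $s=0$ use $\omega(0)$. These maps are Lipschitz and are unaffected by bumps and flat extensions at times $\ge t>0$. Lemma 1(ii) then applies up to the next partition point. ∎

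The same extension shows that $\|\omega(\cdot\wedge t_0)-\omega_0\|$ is a local test functional with zero derivatives at times $t>t_0$.

### 2.5 Moving forward in time

**Lemma 4.** Let $F$ be bounded on bounded sets. Let $\epsilon\in(0,1]$, $\theta\in\Lambda$, $t<s\le T$, and

$$D=\{\theta':t\le t'\le s,\ \|\omega'-\omega\|\le\epsilon\}.$$

Let $u$ be a subsolution with $|u|\le S$ on $D$. If $s-t\le h_0$, there is $\theta'\in D$ with $t'=s$ and $u(\theta')\ge u(\theta)-\epsilon$. Here $h_0>0$ depends only on $\epsilon$, $S$, a bound for $\|\omega\|$, and the local bounds of $F$.

The same holds for jet subsolutions, with $D$ replaced by $D\cap\mathcal E(\theta)$.

*Proof.* Put $K=(2S+2)(4/\epsilon)^4$ and $h_0=\epsilon/(2A)$, with $A$ chosen below. Apply Lemma 2 on $D$, with $\delta=\epsilon/2$, to

$$u(\theta')-KN^4(\omega'-\omega)+A(t'-t).$$

The resulting point satisfies $u(\hat\theta)-KN^4(\hat\omega-\omega)\ge u(\theta)-\epsilon$. Hence $\|\hat\omega-\omega\|<\epsilon$.

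If $\hat t<s$, either notion of subsolution gives $-A+F(\hat\theta,u(\hat\theta),p,X)\ge0$, with $p,X$ bounded independently of $A$. This is impossible for large $A$. So $\hat t=s$. ∎

## 3. Half-relaxed limits

**Proposition 5.** Let $F_n$ satisfy (H) with common constants and converge to $F$ uniformly on compact sets. Let $u_n$ be subsolutions for $F_n$ with a common polynomial bound. Then

$$\bar u(\theta)=\limsup_{n\to\infty,\ \theta'\to\theta}u_n(\theta')$$

is a jet subsolution for $F$. In particular, under (H) every subsolution is a jet subsolution.

*Proof.* Let $(a,p,X)\in J^+\bar u(\theta_0)$ and $\epsilon>0$. With base point $\theta_0$, put

$$\varphi=\bar u(\theta_0)+Q+\epsilon h+KN^3(\omega-\omega_0),\qquad D=\{\theta\in\Lambda^{t_0}:h\le r,\ \rho\le r\}.$$

For $K$ large and $r$ small,

$$\bar u-\varphi\le-\epsilon h/2-\rho^3\quad\text{on }D\cap\mathcal E(\theta_0). \tag{4}$$

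Along a subsequence there are $\theta_n'\to\theta_0$ with $u_n(\theta_n')\to\bar u(\theta_0)$. By Lemma 4 we may assume $t_n'>t_0$. Take $\psi_j$ from Lemma 3 with $B\ge\sup_DL\langle\omega\rangle^2$, and put

$$R_n(\theta)=\psi_{j_n}(\theta)+j_n\|\omega(\cdot\wedge t_0)-\omega_0\|+\frac{t_n'-t_0}{t-t_0}.$$

If $j_n\to\infty$ slowly enough, then $R_n(\theta_n')\le C_0+2$ for large $n$.

Fix $\nu>0$. Apply Lemma 2 on $D$ to $u_n-\varphi-\nu R_n$, with $\delta=1/n$. We obtain points $\theta_n$ with $t_n>t_0$ and

$$\liminf_n\,(u_n-\varphi-\nu R_n)(\theta_n)\ge-\nu(C_0+2).$$

Thus $R_n(\theta_n)$ is bounded. By Lemma 3(c), a subsequence satisfies $\theta_n\to\theta^\nu\in D\cap\mathcal E(\theta_0)$ and $u_n(\theta_n)\to y^\nu$, where

$$\varphi(\theta^\nu)-\nu(C_0+2)\le y^\nu\le\bar u(\theta^\nu).$$

By (4), $\theta^\nu\to\theta_0$ and $y^\nu\to\bar u(\theta_0)$ as $\nu\to0$.

For small $\nu$ and large $n$, the point $\theta_n$ therefore has $h,\rho<r$, and the subsolution inequality applies there. By Lemma 3(b) and (H), the contribution of $\nu R_n$ is nonpositive. Hence

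$$a+\epsilon+F_n\big(\theta_n,u_n(\theta_n),D\varphi(\theta_n),D^2\varphi(\theta_n)\big)\ge-B/n.$$

Let $n\to\infty$, then $\nu\to0$, then $\epsilon\to0$. ∎

## 4. Doubling the variables

A *pair* means $(\theta_1,\theta_2)\in\mathcal E(\theta_0)^2$ with $t_1=t_2$. We use two nonnegative lsc penalties on pairs:

$$\Phi^\beta=\beta N^4(\omega_1-\omega_2),\qquad \Phi^{K,\epsilon}=-K\epsilon\log\Big(1-\frac{|x_1-x_2|^2}{\epsilon^2}\Big).$$

The second is set to $+\infty$ unless $\|\omega_1-\omega_2\|\le\epsilon$ and $|x_1-x_2|<\epsilon$. These two conditions persist along nearby extensions.

Wherever either penalty is finite, its increment along nearby extensions is at most

$$p\cdot(\Delta_1-\Delta_2)+\tfrac\kappa2|\Delta_1-\Delta_2|^2+O(\rho_1^3+\rho_2^3).$$

For $\Phi^\beta$, Lemma 1 allows

$$|p|\le C\beta\|\omega_1-\omega_2\|^3,\qquad \kappa=1+C\beta\|\omega_1-\omega_2\|^2. \tag{5}$$

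For $\Phi^{K,\epsilon}$, put $y=(x_1-x_2)/\epsilon$. The gradient is $p=2Ky/(1-|y|^2)$ and the Hessian is $\epsilon^{-1}[(2K+p\cdot y)I+p\otimes p/K]$. So we may take

$$\kappa=(3K+2|p|^2/K)/\epsilon. \tag{6}$$

**Proposition 6.** Let $U$ and $-V$ be usc on $\mathcal E(\theta_0)$ and bounded on bounded sets. Let $\Phi$ be one of these penalties, and suppose $U(\theta_1)-V(\theta_2)-\Phi$ is bounded above on pairs. For each $\delta>0$ there is a pair $(\hat\theta_1,\hat\theta_2)$, within $\delta$ of the supremum, with the following property.

Suppose $\hat t<T$. Suppose that, on nearby extensions of $\hat\theta_1$ and $\hat\theta_2$ respectively, $U$ is a jet subsolution for $F_1$ and $V$ is a jet supersolution for $F_2$, where $F_1,F_2$ are continuous and bounded on bounded sets. Then there are $|q_1|,|q_2|\le\delta$ and a κ-pair $(X,Y)$ with

$$F_1(\hat\theta_1,U(\hat\theta_1),p+q_1,X+\delta I)\ge F_2(\hat\theta_2,V(\hat\theta_2),p+q_2,Y-\delta I).$$

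Here $p,\kappa$ are given by (5) or (6) at this pair.

*Proof.* **Step 1: separation.** Apply Lemma 2 in dimension $2d$, and write $D\Pi=(q_1,-q_2)$ at the resulting pair. Put $u_1=U$, $u_2=-V$, $p_1=p+q_1$ and $p_2=-p-q_2$. With base point $\hat\theta_i$, define

$$w_i=u_i-u_i(\hat\theta_i)-p_i\cdot\Delta_i-\tfrac\delta2|\Delta_i|^2-K'N^3(\omega_i-\hat\omega_i)-h_i^2,$$

$$\Theta=w_1(\theta_1)+w_2(\theta_2)-\tfrac\kappa2|\Delta_1-\Delta_2|^2+\sum_{i=1}^2(\rho_i^3+h_i^2).$$

For $K'$ large and $r$ small, maximality gives $\Theta\le0$ for all extensions with $h_1=h_2\le2r$ and $\rho_i\le2r$.

Let $C_i$ be the set of extensions of $\hat\theta_i$ with $h_i,\rho_i\le r$. If $h_1\ne h_2$, use Lemma 4 to extend the earlier path to the later time. The explicit terms in $\Theta$ are uniformly continuous. Therefore

$$\Theta\le e(|h_1-h_2|)\quad\text{on }C_1\times C_2,\qquad\text{where }e(s)\to0\text{ as }s\to0. \tag{7}$$

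**Step 2: finite dimensions.** Let $\pi\theta=(h,\Delta)$. The set $\pi(C_i)$ is dense in $O=[0,r]\times\overline B_r$. Define bounded usc functions on $O$ by

$$W_i(z)=\lim_{s\downarrow0}\ \sup\{w_i(\theta):\theta\in C_i,\ |\pi\theta-z|\le s\}.$$

Let $(z_1^n,z_2^n)$, with $z_i^n=(h_i^n,\Delta_i^n)$, maximise

$$W_1(z_1)+W_2(z_2)-\tfrac\kappa2\big(|\Delta_1-\Delta_2|^2+n^2|h_1-h_2|^2\big)$$

on $O^2$. The maximum is nonnegative, so $h_1^n-h_2^n\to0$.

We use the theorem on sums [CIL, Theorem 3.2], which is valid relative to locally compact sets. For the penalty $\frac\kappa2|z_1-z_2|^2$, it provides limiting superjets of the two functions with gradients $\pm\kappa(z_1-z_2)$ and matrices $\mathbf X_1,\mathbf X_2$ such that $(\mathbf X_1,-\mathbf X_2)$ is a κ-pair.

Apply it in the variables $(nh,\Delta)$. The time derivative, spatial gradient and spatial Hessian of these limiting jets are

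$$j_1^n=\big(a_n,\ \kappa(\Delta_1^n-\Delta_2^n),\ X_n\big),\qquad j_2^n=\big(-a_n,\ -\kappa(\Delta_1^n-\Delta_2^n),\ -Y_n\big),$$

where $(X_n,Y_n)$ is a κ-pair.

**Step 3: lifting.** Fix $n$ and $i$. By the definition of limiting jets, there are a point $z$ and a polynomial $\phi$ such that $W_i-\phi$ has a strict maximum over $O$ at $z$, with

$$\big(z,\ W_i(z),\ (\partial_h\phi,D\phi,D^2\phi)(z)\big)$$

arbitrarily close to $(z_i^n,W_i(z_i^n),j_i^n)$.

We have $\sup_{C_i}(w_i-\phi\circ\pi)=(W_i-\phi)(z)$. Along any maximising sequence, $\pi\theta\to z$ and $w_i(\theta)\to W_i(z)$. Lemma 2 therefore gives $\theta_i^n\in C_i$ such that:

- $(\pi\theta_i^n,w_i(\theta_i^n))$ is within $1/n$ of $(z_i^n,W_i(z_i^n))$;
- a regular functional, whose jet is within $1/n$ of $j_i^n$, touches $w_i$ from above at $\theta_i^n$ on $C_i\cap\mathcal E(\theta_i^n)$.

Since the maximum in Step 2 is nonnegative, (7) forces $\theta_i^n\to\hat\theta_i$. Upper semicontinuity then forces $w_i(\theta_i^n)\to0$, that is, $u_i(\theta_i^n)\to u_i(\hat\theta_i)$.

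For large $n$, all nearby extensions of $\theta_i^n$ lie in $C_i$. So $J^+u_1(\theta_1^n)$ and $J^+u_2(\theta_2^n)$ contain, respectively,

$$(a_n,p_1,X_n+\delta I)+o(1)\qquad\text{and}\qquad(-a_n,p_2,-Y_n+\delta I)+o(1).$$

Add the two jet inequalities. The terms $\pm a_n$ cancel. Pass to a convergent subsequence of $(X_n,Y_n)$. ∎

## 5. Proof of Theorem 2

By Proposition 5, it suffices to prove the following.

**Proposition 7.** Assume (H) and either (D) or (E). Let $u,v$ be a jet subsolution and a jet supersolution on $\mathcal E(\theta_0)$, with $u\le v$ at time $T$. Then $u(\theta_0)\le v(\theta_0)$.

*Proof.* Multiplying $u,v$ by $e^{Lt}$ preserves the hypotheses and makes $F$ nonincreasing in $r$. Suppose $u(\theta_0)-v(\theta_0)=6c>0$.

Choose $\mu>0$ with $\mu\chi(\theta_0)\le c$. Both $u-\mu\chi$ and $-(v+\mu\chi)$ are bounded above and tend to $-\infty$ as $\|\omega\|\to\infty$. So for some $R$, the inequality $(u-\mu\chi)(\theta_1)\ge(v+\mu\chi)(\theta_2)$ forces $\|\omega_i\|\le R-1$.

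Take $\psi_n$ from Lemma 3 with $B=L(1+R)^2$, and set

$$U=u-\mu\chi-(c/C_0)\psi_n,\qquad V=v+\mu\chi.$$

Then $U(\theta_0)-V(\theta_0)\ge3c$. By (3) and Lemma 3(b), on $\{\|\omega\|\le R\}$ the function $U$ is a jet subsolution for $F-\mu$ and $V$ is a jet supersolution for $F$.

We can fix $n$ so that

$$U(T,\omega_1)-V(T,\omega_2)\le c\quad\text{whenever }\|\omega_1-\omega_2\|\le1/n. \tag{8}$$

Otherwise there would be a violating pair for each $n$, with $\psi_n(T,\omega_1)$ bounded. By Lemma 3(c), a subsequence would converge to some $(\omega,\omega)$. Semicontinuity would give $u(T,\omega)-v(T,\omega)\ge c$, which is false.

Fix $R'\ge R$ such that $U\le R'$ everywhere and $|U|,|V|\le R'$ on $\{\|\omega\|\le R\}$.

**Case (D).** Apply Proposition 6 with $\Phi^\beta$ and $\delta=1/\beta$. Let $\rho=\|\hat\omega_1-\hat\omega_2\|$. The supremum $S_\beta\ge3c$ is nonincreasing in $\beta$, so

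$$\tfrac\beta2N^4(\hat\omega_1-\hat\omega_2)\le S_{\beta/2}-S_\beta+1/\beta\longrightarrow0.$$

Thus $\beta\rho^4\to0$. For large $\beta$ we have $U(\hat\theta_1)-V(\hat\theta_2)>c$. Hence $\|\hat\omega_i\|\le R-1$, and $\hat t<T$ by (8). Monotonicity in $r$, (H), (D) and (5) give

$$\mu\le m_{R'}(\rho+\rho^2+C\beta\rho^4)+C/\beta\longrightarrow0,$$

a contradiction.

**Case (E).** Let $\Psi(r)=r+\nu e^r$ with $0<\nu e^{R'}\le\min(c,1)$, and put $\widetilde U=\Psi(U)$. Take $(a,p,X)\in J^+\widetilde U(\theta)$ with $\|\omega\|\le R$. Set

$$s=\Psi'(U(\theta))\in[1,2],\qquad X'=X-s^{-2}\Psi''(U(\theta))\,p\otimes p.$$

By the chain rule, $s^{-1}(a,p,X')\in J^+U(\theta)$. The last two inequalities in (E), together with monotonicity in $r$, give

$$\mu\le a+sF(\theta,U,p/s,X'/s)\le a+F(\theta,\widetilde U,p,X)-c_1\nu|p|^2+C\nu(1+|p|).$$

Here $c_1>0$ and $C$ do not depend on $\nu$. Fix $\nu$ small. Then for some $\gamma>0$, the function $\widetilde U$ is a jet subsolution for

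$$F-\mu/2-\gamma|p|^2\qquad\text{on }\{\|\omega\|\le R\}.$$

Apply Proposition 6 to $\widetilde U,V$ with $\Phi^{1,\epsilon}$ and $\delta=\epsilon<\min(c,1/n)$. Since $U\le\widetilde U\le U+c$, we again have $U(\hat\theta_1)-V(\hat\theta_2)>c$. So $\|\hat\omega_i\|\le R-1$ and $\hat t<T$. By (E) and (6),

$$\mu/2+\gamma|p+q_1|^2\le m_{R'}(\epsilon)\,(4+|p|+2|p|^2)+C\epsilon.$$

For small $\epsilon$ this fails for every $p$. ∎

## 6. Proof of Theorem 4

**Lemma 8.** Assume (H). Let $u$ be a jet subsolution, let $t_0<T$, and let $\ell$ be a Lipschitz constant of $F$ in $(p,X)$ near $\theta_0$. Suppose

$$a+F(\theta_0,u(\theta_0),p,X)=-2c<0.$$

Then for every small $\delta>0$ and all sufficiently small $s>0$, some $P\in\mathcal P_\ell(\theta_0)$ satisfies

$$E^P[(u-Q)(\tau,\xi)]\ge u(\theta_0)+cs/2,\qquad \tau=(t_0+s)\wedge\tau_\delta.$$

*Proof.* Let $\mathcal M(q,Z)=\ell|q|+\ell\operatorname{tr}Z^+$. This is the Bellman operator associated with the bounds defining $\mathcal P_\ell$. It is sublinear and satisfies (H) and (D).

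Put $w_0=u-u(\theta_0)-Q-ch$. Upper semicontinuity gives $|u-u(\theta_0)|=-w_0+o(1)$ as $\theta\to\theta_0$. Hence every $(a',q,Z)\in J^+w_0(\theta)$ satisfies

$$0\le a'-c+o(1)-Lw_0(\theta)+\mathcal M(q,Z).$$

So for small $r$, the function $w=e^{-Lh}w_0$ is a jet subsolution for $\mathcal M$ on the extensions of $\theta_0$ with $h,\rho\le r$. Let $|w|\le S$ there.

For $s\le r$ put $I=[t_0,t_0+s]$. Take $\psi_I$ from the proof of Lemma 3, with $B=\ell d$, and let $K(r/8)^4=2S$. On the extensions of $\theta_0$ up to time $t_0+s$, define

$$\tilde w=\max(w-K\psi_I,-S)\ \text{ if }\rho\le r,\qquad \tilde w=-S\ \text{ otherwise}.$$

Then $\tilde w=-S$ for $\rho\ge r/2$. Constants are jet subsolutions for $\mathcal M$, since flat extensions give $a'\ge0$. Therefore $\tilde w$ is a bounded usc jet subsolution for $\mathcal M$. Also $\tilde w(\theta_0)\ge-Cs^2$.

Choose bounded Lipschitz functions $g_j$ decreasing to $\tilde w(t_0+s,\cdot)$ on these extensions. Compare $\tilde w$ with the value function for $\mathcal M$ with terminal datum $g_j$, using the Fact and Propositions 5 and 7. This gives

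$$\tilde w(\theta_0)\le\max_{P\in\mathcal P_\ell(\theta_0)}E^Pg_j.$$

By compactness, some $P\in\mathcal P_\ell(\theta_0)$ has $E^P\tilde w(t_0+s,\xi)\ge-Cs^2$.

For $s<\delta\le r$, fourth moments give $P(\tau_\delta\le t_0+s)\le C_\delta s^2$. Since $\tilde w\le w$ where $\rho\le r$, we obtain $E^Pw_0(\tau,\xi)\ge-C_\delta's^2$. The claim follows. ∎

**Corollary 9.** Under (H), jet subsolutions and subsolutions coincide.

*Proof.* One direction is Proposition 5. For the other, let $u$ be a jet subsolution, let $u-\varphi$ have a maximum over $\Lambda^{t_0}$ at $\theta_0$, and let $(a,p,X)$ be the derivatives of $\varphi$ there. The derivatives of $\varphi-Q$ are continuous and vanish at $\theta_0$. Itô's formula gives, uniformly in $P\in\mathcal P_\ell(\theta_0)$,

$$E^P[(u-Q)(\tau,\xi)]-u(\theta_0)\le E^P[(\varphi-Q)(\tau,\xi)]-\varphi(\theta_0)\le\epsilon(\delta)s,$$

where $\epsilon(0+)=0$. Lemma 8 therefore excludes $a+F<0$. ∎

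*Proof of Theorem 4.* By Proposition 5 and Lemma 8, every subsolution is a $\mathcal P_\ell$-subsolution.

Conversely, let $u$ be a $\mathcal P_\ell$-subsolution and $(a,p,X)\in J^+u(\theta)$. On nearby extensions,

$$u-Q\le u(\theta)+K\big(h^{3/2}+N^3(\omega'-\omega)\big).$$

By Lemma 1 and Itô's formula, the expectation of the last bracket at $\tau\le\tau_\delta$ is at most $C\sqrt\delta\,E^P[\tau-t]$. So for each $\epsilon>0$, the triple $(a+\epsilon,p,X)$ satisfies the $\mathcal P_\ell$ test condition when $\delta$ is small. Thus $u$ is a jet subsolution, and Corollary 9 applies. ∎

The passage from $\mathcal P_\ell$-subsolutions to jet subsolutions uses only extensions. Together with Proposition 7, it therefore also gives comparison on the space of paths starting at the origin, which is the setting of [RTZ].

## 7. Proof of Theorem 3

We use Perron's method. By (3), for large $C$ the functions $-C\chi$ and $C\chi$ are a classical subsolution and supersolution, and $|g|\le C\chi(T,\cdot)$. Let $\mathcal W$ be the set of subsolutions $w$ with $|w|\le C\chi$ and $w(T,\cdot)\le g$. Let $u$ be the usc envelope of $\sup\mathcal W$.

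For each $\theta$, some sequence in $\mathcal W$ has a half-relaxed limit which is at most $u$ and equals $u$ at $\theta$. So $u$ is a subsolution by Proposition 5 and Corollary 9. Lemma 4 with $s=T$ applies uniformly on $\mathcal W$ and gives $u(T,\cdot)\le g$. Thus $u$ is the largest element of $\mathcal W$. Let $u_*$ be its lsc envelope.

**Patching.** Let $(t_1,\omega_1)\in\Lambda$ and $D=\{\theta:t_1\le t\le t_2,\ \|\omega-\omega_1\|\le r\}$. Let $\phi\in C^{1,2}_p(\Lambda^{t_1})$ be a classical subsolution on $D$. Suppose that on $D$:

- $\phi\le u$ where $\|\omega-\omega_1\|=r$;
- at time $t_2$, $\phi\le u$ if $t_2<T$, and $\phi\le g$ if $t_2=T$.

Then $\phi\le u$ on $D$. Indeed, let $w=\max(u,\phi)$ on $D$ and $w=u$ elsewhere. This function is usc. If $w(\theta)>u(\theta)$ and $t<T$, then $D$ contains a neighbourhood of $\theta$ in $\Lambda^t$. So any test functional for $w$ is one for $u$ or, locally, for $\phi$. Hence $w$ is a subsolution. By comparison $w\le C\chi$, so $w\in\mathcal W$ and $w\le u$.

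**Lower bounds propagate backwards.** Let $\bar\theta=(t_2,\bar\omega)$ with $t_2>0$. Suppose that $u(t_2,\cdot)\ge c$ within distance $2r$ of $\bar\omega$; if $t_2=T$, suppose this of $g$ instead. We claim that

$$\liminf_{\theta\to\bar\theta,\ t\le t_2}u(\theta)\ge c. \tag{9}$$

For $t_1<t_2$ close to $t_2$, put $\omega_1=\bar\omega(\cdot\wedge t_1)$ and

$$\phi=c-KN^4(\omega-\omega_1)-A(t_2-t).$$

Choose $K$ so that $\phi\le-C\chi$ where $\|\omega-\omega_1\|=r$. Then choose $A$ so that $\phi$ is a classical subsolution on $D$ whenever $A(t_2-t_1)\le1$. Both choices are independent of $t_1$. Patching bounds the lower limit below by $c-KN^4(\bar\omega-\omega_1)$. Letting $t_1\uparrow t_2$ proves (9). In particular $u_*(T,\cdot)\ge g$.

**The envelope $u_*$ is a supersolution.** Otherwise some $u_*-\varphi$ has minimum zero over $\Lambda^{t_0}$ at a point $\theta_0$ where $\partial_t\varphi+F>0$. For small $r$ and $\epsilon=(r/4)^4$, patching applies with $t_1=t_0$ and $t_2=t_0+r$ to

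$$\phi=\varphi+\epsilon-N^4(\omega-\omega_0)-(t-t_0)^2.$$

So $u\ge u_*(\theta_0)+\epsilon/2$ near $\theta_0$ in $\Lambda^{t_0}$. Together with (9), this contradicts the definition of $u_*(\theta_0)$.

Comparison now gives $u\le u_*$, which proves (a).

For (b), Proposition 5 and Corollary 9 show that the upper and lower half-relaxed limits are a subsolution and a supersolution. By Lemma 4, their terminal values are respectively at most and at least $g$. Comparison shows that both equal $u$. ∎

## 8. The critical exponent: proof of Theorem 1(a)

Since $\sigma$ is bounded, we may assume α = 1/2. At this exponent the doubling argument leaves an error of order $1/\gamma$, where $\gamma|p|^2$ is the gain from the convex change of unknown. We make $\gamma$ arbitrarily large by first subtracting an approximate hedge of the optimal reward.

**Relaxed controls.** Let $\mathcal S(\theta)$ be the set of laws of $(\xi,\mathbf m)$ with the following properties. The measure $\mathbf m=\mathbf m_s(dc)\,ds$ is a relaxed control, and $\xi=\omega$ on $[0,t]$. After time $t$,

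$$M=\xi-\int_t^\cdot b_s\,ds\quad\text{is a martingale with}\quad d\langle M\rangle_s=\Sigma_s\,ds.$$

Here $b_s,\Sigma_s,f_s$ are the $\mathbf m_s$-averages of $b,\sigma\sigma^\top,f$ at $(s,\xi)$.

For bounded continuous coefficients, the following facts are standard [ENJ, ET].

- The set $\mathcal S(\theta)$ is nonempty and convex.
- If $\theta_n\to\theta$ and $P_n\in\mathcal S(\theta_n)$, a subsequence converges to an element of $\mathcal S(\theta)$. This remains true if $P_n$ corresponds to coefficients whose uniform distance from the given ones tends to zero.
- Conditional laws at a stopping time $\tau$ belong almost surely to $\mathcal S(\tau,\xi)$.

Fix $\theta_0$ with $t_0<T$. For $G$ usc, bounded above and of polynomial growth, put

$$\mathcal V(G)=\max_{P\in\mathcal S(\theta_0)}E^P\Big[G(\xi)+\int_{t_0}^Tf_s\,ds\Big].$$

We prove two claims.

**(I)** If $u$ is a subsolution bounded above, then $u(\theta_0)\le\mathcal V(u(T,\cdot))$.

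**(II)** If $v$ is a supersolution and $G\le v(T,\cdot)$, then $v(\theta_0)\ge\mathcal V(G)$.

They imply Theorem 1(a). Comparison follows by applying (I) to $u-\mu\chi$, then (II), and letting $\mu\to0$. For bounded continuous $g$, the solution from Theorem 3 is bounded by comparison, so it equals $\mathcal V(g)$ at $\theta_0$. Without control and with $f=0$, linearity gives $\mathcal V(-g)=-\mathcal V(g)$, which is uniqueness in law.

### Proof of (I)

By inf-convolution in $\theta$, approximate $(\sigma,b,f)$ within $\epsilon_n\to0$ by bounded continuous coefficients that are Lipschitz in $\theta$. Let the controller add to each coefficient a further control of size at most $\epsilon_n$. The resulting operator $F_n$ satisfies (H) and (D), and $F_n\ge F$. So $u$ is a subsolution for $F_n$.

Take bounded Lipschitz $g_n\downarrow u(T,\cdot)$. By the Fact and Theorem 2, $u(\theta_0)$ is at most the value of the $n$-th problem with terminal reward $g_n$. A subsequence of $1/n$-optimal laws converges to some $P\in\mathcal S(\theta_0)$. For each fixed $j$ we get $u(\theta_0)\le E^P[g_j+\int f_s\,ds]$. Let $j\to\infty$.

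### Proof of (II)

Replacing $v$ by $v+\mu\chi$, and letting $\mu\to0$ at the end, we may assume $v\ge c\|\omega\|^2-C$ with $c>0$.

**Step 1: an optimal law with martingale representation.** The $\xi$-marginals of the maximisers for $\mathcal V(G)$ form a compact convex set. Let $P$ be an extreme point of this set. Replace an accompanying control by its predictable projection onto the filtration of $\xi$. This preserves admissibility and the expected reward. So we may regard $\mathbf m$, and hence $M$, as a functional of $\xi$.

Suppose $P=\frac12(P_1+P_2)$ and $M$ is a local martingale under both $P_i$. Since $P_i\ll P$, the initial segment and the quadratic variation are unchanged. So both $P_i$ are admissible with this control. Their rewards average to the maximum, so both are optimal. Hence $P_1=P_2=P$.

Thus $P$ is extremal among the laws making $M$ a local martingale. By the Jacod–Yor theorem [JY], every bounded function of $\xi$ is then its expectation plus a stochastic integral with respect to $M$.

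Fix a bounded Lipschitz $g\le v(T,\cdot)$ and write

$$g(\xi)+\int_{t_0}^Tf_s\,ds=J+\int_{t_0}^TZ^*\cdot dM,\qquad J\in\mathbb R.$$

It suffices to prove $v(\theta_0)\ge J$, because we can then let $g\uparrow v(T,\cdot)\ge G$.

**Step 2: a simple hedge.** Fix $\gamma>0$. There are a partition $t_0=s_0<\dots<s_m=T$ and bounded Lipschitz functionals $Z_j$ such that

$$Z(t,\omega)=Z_j(\omega(\cdot\wedge s_j)),\qquad s_j\le t<s_{j+1},$$

satisfies

$$E^P\exp\Big(-\gamma\int_{t_0}^T(Z^*-Z)\cdot dM\Big)\le2. \tag{10}$$

To see this, first stop $Z^*$ when $\int|Z^*|^2ds$ reaches a high level. The error is uniformly bounded and tends to zero. Next truncate the integrand. Finally approximate it in $L^2$, with a common bound, by integrands of the stated form. In each of the last two steps, the errors tend to zero in probability and have uniformly bounded quadratic variation. Their exponentials therefore tend to 1 in every $L^q$, $q<\infty$. This proves (10).

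On $\mathcal E(\theta_0)$ define

$$\mathcal I(t,\omega)=\sum_jZ_j(\omega(\cdot\wedge s_j))\cdot\big(\omega(s_{j+1})-\omega(s_j)\big).$$

This functional has linear growth, is Lipschitz on bounded sets, and vanishes at $\theta_0$. It is regular with jet $(0,Z(\theta),0)$. So $V=v-\mathcal I$ is a jet supersolution for $F(\theta,p+Z(\theta),X)$.

**Step 3: a risk-sensitive subsolution.** On $\mathcal E(\theta_0)$ define $w$ by

$$e^{-\gamma w(\theta)}=\min_{P'\in\mathcal S(\theta)}E^{P'}\exp\Big(-\gamma\Big[g(\xi)-\mathcal I(T,\xi)+\int_t^T(f_s+Z\cdot b_s)\,ds\Big]\Big).$$

The function $w$ is usc by the compactness property of $\mathcal S$. It has linear growth because the coefficients are bounded. By (10),

$$w(\theta_0)\ge J-\gamma^{-1}\log2. \tag{11}$$

We claim that every $(a,p,X)\in J^+w(\theta)$ satisfies

$$a+F(\theta,p+Z(\theta),X)\ge\tfrac{\gamma\lambda}2|p|^2. \tag{12}$$

For $\epsilon>0$ and $K$ large, $\varphi=w(\theta)+Q+\epsilon h+KN^3(\omega'-\omega)$ dominates $w$ on nearby extensions. Take $\delta$ so small that $w\le\varphi$ and $Z$ is constant up to $\tau_\delta$. Conditioning a minimiser $P'$ at $\tau_\delta$ gives

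$$E^{P'}e^{-\gamma R_{\tau_\delta}}\le1,\qquad R_s=\varphi(s,\xi)-\varphi(\theta)+\int_t^s(f_l+Z\cdot b_l)\,dl.$$

By Itô's formula, the drift of $e^{-\gamma R}$ is at least

$$-\gamma e^{-\gamma R}\Big[\partial_t\varphi+F(\cdot,D\varphi+Z,D^2\varphi)-\tfrac{\gamma\lambda}2|D\varphi|^2\Big].$$

If the bracket were negative at $\theta$, this drift would be positive up to $\tau_\delta$ for small $\delta$, a contradiction. Letting $\epsilon\to0$ proves (12).

**Step 4: doubling.** Put

$$K=\frac{24c_\sigma^2}{\gamma\lambda},\qquad C_1=\frac{109c_\sigma^4}{\gamma\lambda},\qquad U=w-C_1(T-t).$$

Suppose $U(\theta_0)>V(\theta_0)$. Apply Proposition 6 with $\Phi^{K,\epsilon}$ and $\delta=\epsilon$ small. It applies because $Z$ is constant along nearby extensions.

The resulting pairs stay in a bounded set, since $U$ has linear growth and $V$ grows at least quadratically. They have $\hat t<T$, since $U\le g-\mathcal I\le V$ at time $T$ and $g-\mathcal I$ is Lipschitz on bounded sets. Also $|Z(\hat\theta_1)-Z(\hat\theta_2)|\le C\epsilon$.

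By (12), (2) and the uniform continuity of $b$ and $f$, as $\epsilon\to0$,

$$C_1+\tfrac{\gamma\lambda}2|p+q_1|^2\le\tfrac32c_\sigma^2\kappa\epsilon+o(1)(1+|p|).$$

By (6),

$$\tfrac32c_\sigma^2\kappa\epsilon=\frac{108c_\sigma^4}{\gamma\lambda}+\frac{\gamma\lambda}8|p|^2.$$

Since $|p+q_1|^2\ge\frac12|p|^2-\epsilon^2$, we obtain

$$\frac{c_\sigma^4}{\gamma\lambda}+\frac{\gamma\lambda}8|p|^2\le o(1)(1+|p|),$$

which is impossible. Hence $U(\theta_0)\le V(\theta_0)=v(\theta_0)$. By (11),

$$v(\theta_0)\ge J-\frac1\gamma\Big(\log2+\frac{109c_\sigma^4T}{\lambda}\Big).$$

Let $\gamma\to\infty$. ∎

## 9. The counterexample: proof of Theorem 1(b)

On each of a sequence of intervals accumulating at time zero, the volatility tests whether it was slightly raised on the preceding interval and copies the answer.

**Construction.** Put $\epsilon=2\gamma-\frac12>0$. Choose $T=t_1>t_2>\cdots\downarrow0$ such that $I_n=[t_{n+1},t_n]$ has length $c\,n^{-1-\epsilon}$. Let $J_n$ be the middle third of $I_n$. Let $\beta_n:[0,T]\to[0,1]$ be Lipschitz, equal to 1 on $J_n$, and zero outside $I_n$. Put

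$$h_n=2^{-n},\qquad m_n=4^n\lceil n^\epsilon\rceil.$$

Divide $J_n$ into $m_n$ equal intervals, and let $\Delta_j\omega$ be the increments of $\omega$ over them. With $[y]_0^1=\min(1,\max(0,y))$, define

$$S_n(\omega)=\Big(|J_n|^{-1}\sum_{j=1}^{m_n}|\Delta_j\omega|^2\Big)^{1/2},\qquad s_n(\omega)=\Big[\frac{2(S_n(\omega)-1)}{h_n}-\frac12\Big]_0^1,$$

$$\sigma(t,\omega)=1+\sum_{n\ge1}h_n\beta_n(t)\,s_{n+1}(\omega).$$

On $I_n$ this depends only on the path over the earlier interval $J_{n+1}$. The series converges uniformly and its terms are Lipschitz on $\Lambda$. So $\sigma$ is uniformly continuous, and $1\le\sigma\le3/2$.

**Modulus of continuity.** The Lipschitz constant of $s_n$ is at most

$$L_n=4h_n^{-1}\sqrt{m_n/|J_n|}\le C4^nn^{2\gamma}.$$

For $t\in I_n$ and $0<\rho=\|\omega-\eta\|\le\frac12$,

$$|\sigma(t,\omega)-\sigma(t,\eta)|\le h_n\min(1,L_{n+1}\rho).$$

If $4^{-n}\le\rho$, this is at most $\sqrt\rho$. Otherwise $n\le\log_4(1/\rho)$, and it is at most

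$$h_n\sqrt{L_{n+1}\rho}\le Cn^\gamma\sqrt\rho\le C\sqrt\rho\,\log^\gamma(1/\rho).$$

**Two solutions.** Let $W$ be a Brownian motion and $E_n=\{|S_n(W)-1|\le h_n/8\}$. The variable $m_nS_n(W)^2$ is chi-square with $m_n$ degrees of freedom. Use $|S-1|\le|S^2-1|$ and the standard bound $P(|\chi_m^2/m-1|>y)\le2e^{-my^2/8}$ for $0<y<1$. This gives

$$P(E_n^c)\le2\exp(-n^\epsilon/512).$$

So almost surely $E_n$ holds for all large $n$.

Define random maps of $[0,1]$ into itself by

$$T_n(y)=\Big[\frac{2\big((1+h_ny)S_n(W)-1\big)}{h_n}-\frac12\Big]_0^1.$$

On $E_n$ we have $T_n(0)=0$. We also have $T_n(1)=1$ there, since $(1+h_n)(1-h_n/8)\ge1+3h_n/4$.

For $i\in\{0,1\}$, the sequence $T_n\circ T_{n+1}\circ\cdots\circ T_k(i)$ is therefore almost surely constant for large $k$. Call its limit $y_n^i$. It is measurable with respect to $W|_{[0,t_n]}$. It satisfies $y_n^i=T_n(y_{n+1}^i)$ for all $n$, and $y_n^i=i$ for all large $n$. Put

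$$\xi^i_t=\int_0^t\Big(1+\sum_nh_n\beta_n(s)\,y_{n+1}^i\Big)dW_s.$$

The integrand is adapted. On $J_n$ we have $d\xi^i=(1+h_ny_{n+1}^i)\,dW$, so

$$s_n(\xi^i)=T_n(y_{n+1}^i)=y_n^i.$$

Thus $\xi^0$ and $\xi^1$ are strong solutions of $d\xi=\sigma(t,\xi)\,dW$. Since $s_n(\xi^i)\to i$ almost surely, their laws are mutually singular.

**No viscosity solution.** Choose $n$ so that $g=s_n$ satisfies $Eg(\xi^0)\ne Eg(\xi^1)$. Suppose $u$ is a solution of (1) for $F=\frac12\sigma^2X$ with terminal datum $g$.

For $t\ge t_{k+1}$, the coefficient $\sigma$ agrees with its $k$-th partial sum, which is Lipschitz. By the Fact and Propositions 5 and 7, $u$ agrees at these times with the expected terminal reward for that Lipschitz equation. Hence

$$Eg(\xi^i)=E\,u(t_{k+1},\xi^i)\longrightarrow u(0,0)\qquad(k\to\infty)$$

for both values of $i$, a contradiction. So no solution exists. Since $F$ satisfies (H), Theorem 3 shows that comparison fails. ∎
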